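# DECAY OF CORRELATIONS AND CRITICALITY FOR SPINS ON SPHERES OF ANY DIMENSION

Claude

*Autonomous unpublished manuscript*

We consider ferromagnetic systems of unit vectors in $\mathbb R^N$. For $N\le4$ it has been known since 1980 that summable correlations must decay exponentially. We prove this for every $N$, on every finite graph, with an explicit rate. First the uniform measure on the sphere is approximated by polynomially weighted Gaussian measures, and this leads to a bound on four-point functions. We then obtain an inequality of Simon type with constants that do not depend on $N$. Multicomponent $|\phi|^4$ fields are also treated. As an application, we show that on the cubic lattice in three or more dimensions the high-temperature phase always ends at a critical point. There the susceptibility diverges, and there is a Gibbs state with nonsummable correlations but no long-range order.

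**1. Introduction.** Systems of interacting unit vectors are basic models in statistical mechanics, where they are called $O(N)$ models. A central question about such a system is how its high-temperature phase ends. The correlations might become long-ranged gradually, or the system might jump from a disordered state to an ordered one. Jumps do occur for some nonlinear interactions [18], so symmetry alone does not decide the matter.

Consider spins $\phi_x\in S^{N-1}$ with ferromagnetic couplings $J_{xy}$ and two-point function $G_{xy}$. For Ising spins, Simon [17] bounded $G_{xy}$ by a sum of products of correlations over a surface separating $x$ from $y$, and deduced that summable correlations decay exponentially. Lieb [13] refined the inequality. Aizenman and Simon [1] obtained an inequality of this type for $N=2,3,4$. They combined a local Ward identity with inequalities between different spin components [6, 11] which are available only for $N\le4$.

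To our knowledge the case $N\ge5$ has remained open. The random walk representation [3] applies to every $N$, but it produces correlations of models with weakened couplings. Returning to the original model requires the second Griffiths inequality, which is not known for $N\ge3$. Exponential decay is known above the mean-field temperature [1], and for sufficiently large $N$ at any fixed temperature above that of the spherical transition [12]. It was recently proved at all temperatures on the square lattice for $N\ge3$ [4, 16]. None of these results describes the end of the high-temperature phase in dimension $d\ge3$.

We shall prove, for every $N\ge2$ and every set $S$ containing $x$ but not $y$, that

$$G_{xy}\le 2\sum_{u\in S,\ v\notin S}J_{uv}\,(G_{xu}G_{vy}+G_{xv}G_{uy}).$$

It follows that the correlation length is at most a constant times the susceptibility, and we show that the susceptibility cannot jump to infinity.

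Our starting point is the treatment of spherical distributions by Dryden [5], who replaces the unit norm constraint by a Gaussian vector in high dimension. We use three ingredients of that approach. The norm of an $N_p(0,I_p/p)$ vector tends to 1. A quadratic exponent on the sphere may be shifted by a constant on its diagonal. A linear exponent acts as a Cameron–Martin shift of the Gaussian measure. Here $N$ stays fixed, and only the radius is borrowed from dimension $p\to\infty$.

In Section 2 we define the model and construct the Gaussian approximation. In Section 3 we prove the correlation inequalities, and in Section 4 we extend them to $|\phi|^4$ fields. In Section 5 we apply them to the cubic lattice. We end with a discussion of what is not proved.

## 2. Spin models and Gaussian measures.

2.1. *The $O(N)$ model.* Let $V$ be a finite set and $N\ge2$. Let $J_{xy}=J_{yx}\ge0$, with $J_{xx}=0$. Write $\mu_S$ for the uniform probability measure on $S^{N-1}$, and $\langle\cdot\rangle$ for expectation under the probability measure proportional to

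$$\exp\Big(\sum_{\{x,y\}}J_{xy}\,\phi_x\cdot\phi_y\Big)\prod_{x\in V}\mu_S(d\phi_x).\tag{1}$$

Superscripts denote components. For sites that need not be distinct, define

$$G_{xy}=\langle\phi_x^1\phi_y^1\rangle,\qquad P(xz|yw)=\langle\phi_x^1\phi_z^1\phi_y^2\phi_w^2\rangle,\qquad U(xz|yw)=P(xz|yw)-G_{xz}G_{yw}.$$

We also write

$$\kappa=\max_x\sum_yJ_{xy},\qquad\chi=\max_x\sum_yG_{xy},$$

and $\rho$ for the distance in the graph with edge set $\{J_{xy}>0\}$. The quantity $\chi$ is the susceptibility.

Every monomial in the components has a nonnegative integral against $\mu_S$. Expanding the exponential in (1), and using the Cauchy–Schwarz inequality for the upper bound, gives

$$0\le G_{xy}\le1/N,\qquad P(xz|yw)\ge0.\tag{2}$$

For any $O(N)$-invariant measure with finite fourth moments,

$$\langle\phi_x^i\phi_y^j\phi_z^k\phi_w^l\rangle=\delta_{ij}\delta_{kl}P(xy|zw)+\delta_{ik}\delta_{jl}P(xz|yw)+\delta_{il}\delta_{jk}P(xw|yz).\tag{3}$$

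In particular, $P$ and $U$ depend only on the pairing of their four arguments.

THEOREM 2.1 ([1]). *If $x\in S\subset V$ and $y\notin S$, then*

$$G_{xy}=\sum_{u\in S,\ v\notin S}J_{uv}\{P(xu|yv)-P(xv|yu)\}.\tag{4}$$

PROOF. The vector field $X=\sum_{u\in S}(\phi_u^1\,\partial/\partial\phi_u^2-\phi_u^2\,\partial/\partial\phi_u^1)$ preserves $\prod\mu_S$. Hence $\langle Xg\rangle+\langle g\,XE\rangle=0$ for polynomial $g$, where $E$ is the exponent in (1). We have

$$XE=\sum_{u\in S,\ v\notin S}J_{uv}(\phi_u^1\phi_v^2-\phi_u^2\phi_v^1).$$

Take $g=\phi_x^1\phi_y^2$, for which $Xg=-\phi_x^2\phi_y^2$. □

2.2. *Gaussian convolution and zeros.* Write $z=(z_1,z_\perp)\in\mathbb C^N$ and

$$\Omega=\{z:\operatorname{Re}z_1>|\operatorname{Im}z_\perp|\}.$$

We need to know that Gaussian convolution preserves the absence of zeros in this convex cone. This is a statement of Lee–Yang type, and such domains appear in [7, 14]. It serves here as a tool and is not put forward as the contribution of the paper. We give a full proof because the published results we know do not cover isotropic couplings on general graphs with $N\ge4$; see [8, 10].

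The substitution $z=(w_1,iw_\perp)$ turns $\Omega$ and the Laplacian $\Delta$ into

$$T=\{w:\delta(w)>0\},\qquad\square=\partial_1^2-\sum_{j\ge2}\partial_j^2,$$

where $\delta(w)=\operatorname{Re}w_1-|\operatorname{Re}w_\perp|$. Note that $\delta(w+w')\ge\delta(w)+\delta(w')$. Let $\Gamma=\{a\in\mathbb R^N:a_1\ge|a_\perp|\}$.

LEMMA 2.2. *Let $Q$ be a polynomial with no zeros in $T$, and let $a\in\Gamma$. Then $\operatorname{Re}(\partial_aQ/Q)\ge0$ on $T$. Moreover, $\partial_1Q$ either vanishes identically or has no zeros in $T$.*

PROOF. For $w\in T$, all roots $\tau_j$ of $\tau\mapsto Q(w+\tau a)$ have negative real part, and $\partial_aQ(w)/Q(w)=-\sum_j1/\tau_j$. The second statement follows from the open mapping theorem applied to $\partial_1Q/Q$. □

LEMMA 2.3. *Let $R$ be a polynomial with no zeros in $T$, such that $R(0)=0$ and $\partial_1R(0)\ne0$. Then $\operatorname{Re}\{\square R(0)/\partial_1R(0)\}\ge0$.*

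PROOF. Normalize so that $\partial_1R(0)=1$, and write $R(w)=\ell(w)+\frac12K(w,w)+O(|w|^3)$. By continuity, the inequality of Lemma 2.2 holds at all points of $\overline T$ where $R\ne0$.

Let $a\in\Gamma$. At $w=\tau e_1$, with $\tau\ne0$ small and $\operatorname{Re}\tau\ge0$, we have $\partial_aR/R=\ell(a)/\tau+O(1)$. Hence $\ell(a)$ is real and nonnegative. Since $\Gamma$ spans $\mathbb R^N$, the form $\ell$ is real.

Now let $b\in\mathbb R^N$ with $\ell(b)\ne0$. For small real $s\ne0$,

$$\frac{\partial_aR}{R}(isb)=\frac{\ell(a)}{is\,\ell(b)}+\frac{K(a,b)}{\ell(b)}-\frac{\ell(a)K(b,b)}{2\ell(b)^2}+O(s).$$

The first term is purely imaginary. Writing $H=\operatorname{Re}K$ and letting $s\to0$ gives

$$2\ell(b)H(a,b)\ge\ell(a)H(b,b),\tag{5}$$

and by continuity (5) holds for all real $b$.

Orthogonal transformations of $w_\perp$ preserve $T$ and $\square$, so we may assume that $\ell(w)=w_1+\lambda w_2$ with $\lambda\ge0$. Take $b=e_1+e_2$. The choice $a=b$ in (5) gives $H(b,b)\ge0$. The choice $a=e_1-e_2$ then gives $H_{11}-H_{22}=H(a,b)\ge0$. For $j\ge3$, taking $a=e_1$ and $b=e_j$ gives $H_{jj}\le0$. Therefore $\operatorname{Re}\square R(0)\ge0$. □

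PROPOSITION 2.4. *If a polynomial $Q$ has no zeros in $T$, then neither does $Q_t=e^{t\square}Q$, for any $t\ge0$.*

PROOF. We use induction on the degree, the case of constants being trivial. On polynomials of bounded degree the operators $e^{s\square}$, $s\in\mathbb R$, form a continuous group which commutes with translations and derivatives.

Suppose that $Q_{\bar t}$ has a zero in $T$. Then for some $\varepsilon>0$,

$$\Lambda=\sup\{\delta(w)-\varepsilon t:0\le t\le\bar t,\ Q_t(w)=0\}\in(0,\infty].$$

Choose a maximizing sequence $(t_n,w^{(n)})$ with $t_n\to t_*$. Then $\delta(w^{(n)})\to D=\Lambda+\varepsilon t_*>0$. Let $R_n=c_nQ_{t_n}(w^{(n)}+\cdot)$, where $c_n$ makes the coefficient vector a unit vector. Along a subsequence $R_n\to R$, with $R\not\equiv0$ and $R(0)=0$. For each fixed $t$,

$$c_nQ_t(w^{(n)}+\cdot)\to e^{(t-t_*)\square}R\not\equiv0.\tag{6}$$

Take $t=0$ in (6). By superadditivity of $\delta$ and Hurwitz's theorem, $e^{-t_*\square}R$ has no zeros in $\{\delta>-D\}$. If $D=\infty$, this polynomial is a nonzero constant, and hence so is $R$. If $t_*=0$, then $R(0)\ne0$. Both conclusions contradict $R(0)=0$, so $\Lambda<\infty$ and $t_*>0$.

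Next take $0\le t\le t_*$. If $\delta(w)>\varepsilon(t-t_*)$, then $\delta(w^{(n)}+w)-\varepsilon t>\Lambda$ for large $n$, locally uniformly in $w$. The definition of $\Lambda$ and Hurwitz's theorem show that

$$e^{s\square}R\text{ has no zeros in }\{\delta>\varepsilon s\},\qquad-t_*\le s\le0.\tag{7}$$

In particular $R$ has no zeros in $T$.

Since $R(0)=0\ne R(e_1)$, we have $\partial_1R\not\equiv0$, and so $\partial_1Q\not\equiv0$. By Lemma 2.2 and the induction hypothesis, $\partial_1Q_{t_n}$ has no zeros in $T$. Hence $\partial_1R$ has no zeros in $\{\delta>-D\}$, and $\partial_1R(0)\ne0$.

The implicit function theorem now gives a smooth $\tau(s)$ with $\tau(0)=0$ and $(e^{s\square}R)(\tau(s)e_1)=0$. By (7), $\operatorname{Re}\tau(s)\le\varepsilon s$ for small $s<0$, so $\operatorname{Re}\tau'(0)\ge\varepsilon$. But $\tau'(0)=-\square R(0)/\partial_1R(0)$, which contradicts Lemma 2.3. □

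2.3. *Sequences of Gaussian approximations.* Call a probability measure on $(\mathbb R^N)^V$ *admissible* if its density is proportional to

$$F(\phi)\exp\Big(-\frac12\sum_xp_x|\phi_x|^2\Big),\qquad p_x>0,\tag{8}$$

where $F$ is a polynomial which is nonnegative at real points, is invariant under a common orthogonal transformation of the spins, and has no zeros in $\Omega^V$.

PROPOSITION 2.5. *There are admissible measures whose moments converge to those of* (1).

PROOF. We first check that $z\cdot z\notin(-\infty,0]$ for $z=u+iv\in\Omega$, where the dot product is bilinear. Otherwise $u\cdot v=0$ and $|v|\ge|u|$. Since $u_1>|v_\perp|$, the relation $u_1|v_1|=|u_\perp\cdot v_\perp|$ gives $|v_1|\le|u_\perp|$. Then $|v|<|u|$, a contradiction.

For an integer $m\ge1$ put $p=N+2m$, and define

$$B_m(\phi)=\prod_{\{x,y\}}\Big\{1+\frac{J_{xy}}{2m}(\phi_x+\phi_y)\cdot(\phi_x+\phi_y)\Big\}^m,\qquad F_m=B_m\prod_x(\phi_x\cdot\phi_x)^m.$$

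As $\Omega$ is closed under addition, $F_m$ has no zeros in $\Omega^V$. So $F=F_m$ and $p_x=p$ define an admissible measure.

This measure is proportional to $B_m\prod_x\nu_m(d\phi_x)$, where $\nu_m$ has density proportional to $|\phi|^{2m}e^{-p|\phi|^2/2}$. Under $\nu_m$ the direction is uniform and independent of the radius, and the radius has the law of the norm of an $N_p(0,I_p/p)$ vector. Hence $\nu_m\to\mu_S$ weakly, as in [5], Section 2.1. Also, for each $b>0$,

$$\int e^{b|\phi|^2}d\nu_m=(1-2b/p)^{-p/2}\to e^b.$$

At real points we have, locally uniformly,

$$B_m\to B=\exp\Big(\frac12\sum_{\{x,y\}}J_{xy}|\phi_x+\phi_y|^2\Big),\qquad0\le B_m\le B\le e^{\kappa\sum_x|\phi_x|^2}.$$

By uniform integrability, $\int gB_m\prod d\nu_m\to\int gB\prod d\mu_S$ for every polynomial $g$. On the product of spheres, $B$ is a constant multiple of the exponential in (1). □

## 3. Correlation inequalities.

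3.1. *Four-point functions.* For $N\le4$ the input to [1] is the inequality $U\le0$. We replace it by the negativity of a quadratic form, which turns out to be enough. Newman [15] derived moment inequalities from the location of zeros, and the differentiation below is a version of the Rayleigh inequality for stable polynomials [2].

THEOREM 3.1. *For the model* (1), *for all $x,y\in V$ and all $f\in\mathbb R^V$,*

$$\sum_{z,w}f_zf_w\,U(xz|yw)\le0.\tag{9}$$

*Consequently, for all $x,y,z,w$,*

$$|U(xz|yw)+U(xw|yz)|\le2\,(G_{xz}G_{yw}G_{xw}G_{yz})^{1/2}.\tag{10}$$

PROOF. By Proposition 2.5 it suffices to prove (9) for an admissible measure. Shifting the Gaussian measure in (8) gives

$$\big\langle e^{\sum_xh_x\cdot\phi_x}\big\rangle=c\,\exp\Big(\sum_x\frac{h_x\cdot h_x}{2p_x}\Big)\,\widetilde F\big((h_x/p_x)_x\big),\qquad\widetilde F=\prod_xe^{\Delta_x/(2p_x)}F,\tag{11}$$

with $c>0$. Apply Proposition 2.4 at one site at a time, with the other variables fixed in $\Omega$. This shows that $\widetilde F$ has no zeros in $\Omega^V$.

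Let $n=(1,i,0,\ldots,0)$, which corresponds to $e_1+e_2\in\Gamma$. Consider the logarithmic derivative of (11) with respect to $h_x$ in the direction $n$. The polynomial factor contributes a nonnegative real part on $\Omega^V$, by Lemma 2.2. So does the exponential factor, since $\operatorname{Re}(n\cdot h_x)=\operatorname{Re}h_x^1-\operatorname{Im}h_x^2\ge0$. By continuity, the logarithmic derivative has nonnegative real part wherever (11) is nonzero in $\overline\Omega{}^V$.

Write $\phi^\pm=\phi^1\pm i\phi^2$ and $Y=\sum_zf_z\phi_z^-$. For $\alpha\in[0,\infty)^V$ put

$$\mathcal L(\alpha)=\Big\langle\exp\Big(\sum_z\alpha_z\phi_z^++iY\Big)\Big\rangle.$$

This is (11) at $h_z=\alpha_zn+if_z\bar n\in\overline\Omega$. By rotation invariance, a moment vanishes unless it contains equally many factors $\phi^+$ and $\phi^-$. Using (3), with $n\cdot n=0$ and $n\cdot\bar n=2$, we find

$$\mathcal L(0)=1,\qquad\partial_x\mathcal L(0)=i\langle\phi_x^+Y\rangle=2i\sum_zG_{xz}f_z,$$

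$$\partial_x\partial_y\mathcal L(0)=-\tfrac12\langle\phi_x^+\phi_y^+Y^2\rangle=-4\sum_{z,w}f_zf_wP(xz|yw).$$

Thus $\operatorname{Re}(\partial_x\mathcal L/\mathcal L)$ vanishes at $\alpha=0$ and is nonnegative for small $\alpha\ge0$. Its derivative in $\alpha_y$ at 0 is therefore nonnegative. That derivative equals $-4\sum_{z,w}f_zf_wU(xz|yw)$, which proves (9).

Now return to (1), and take $f=s\mathbf 1_z+t\mathbf 1_w$. For all real $s,t$,

$$s^2U(xz|yz)+st\{U(xz|yw)+U(xw|yz)\}+t^2U(xw|yw)\le0.$$

So the left side of (10) is at most $2\{U(xz|yz)U(xw|yw)\}^{1/2}$. By (9) and (2), $0\le-U(xz|yz)\le G_{xz}G_{yz}$, and likewise with $w$ in place of $z$. This gives (10). □

Adding the products of two-point functions to (10) yields

$$P(xz|yw)+P(xw|yz)\le\big\{(G_{xz}G_{yw})^{1/2}+(G_{xw}G_{yz})^{1/2}\big\}^2\le2(G_{xz}G_{yw}+G_{xw}G_{yz}).\tag{12}$$

3.2. *Simon's inequality and exponential decay.* We can now prove the main inequality.

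THEOREM 3.2. *For every $N\ge2$, if $x\in S\subset V$ and $y\notin S$, then*

$$G_{xy}\le2\sum_{u\in S,\ v\notin S}J_{uv}\,(G_{xu}G_{vy}+G_{xv}G_{uy}).\tag{13}$$

PROOF. By (2), the bracket in (4) is at most $P(xu|yv)+P(xv|yu)$. Apply (12). □

The passage from (13) to exponential decay follows Simon [17]. For an integer $r\ge0$ let

$$\psi_r(x)=2\sum_{\rho(x,u)\le r<\rho(x,v)}J_{uv}(G_{xu}+G_{xv}).$$

THEOREM 3.3. (i) *Let $M\ge1$ be an integer and $0<\theta<1$. Suppose that for each $x$ there is an $r<M$ with $\psi_r(x)\le\theta$. Then*

$$G_{xy}\le N^{-1}\theta^{\lfloor\rho(x,y)/M\rfloor}\qquad\text{for all }x,y.$$

(ii) *The hypothesis always holds with $\theta=\frac12$ and $M=\lfloor4\kappa\chi\rfloor+1$.*

PROOF. Suppose $\rho(x,y)\ge M$, and let $S$ be the ball of radius $r$ about $x$. By (13),

$$G_{xy}\le\theta\max\{G_{by}:\rho(x,b)\le M\}.$$

Hence $g_k=\max\{G_{xy}:\rho(x,y)\ge kM\}$ satisfies $g_k\le\theta g_{k-1}$, while $g_0\le1/N$. This proves (i).

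Each edge leaves at most one ball centered at $x$. Therefore

$$\sum_{r\ge0}\psi_r(x)\le2\sum_{\{u,v\}}J_{uv}(G_{xu}+G_{xv})\le2\kappa\chi.$$

So one of the first $M$ terms is at most $2\kappa\chi/M<\frac12$. □

For finite-range couplings on $\mathbb Z^d$, (13) passes to any weak limit of free or periodic finite-volume measures. The same proof then gives exponential decay in every such limit for which $\kappa$ and $\chi$, defined by suprema, are finite.

3.3. *Dependence on the couplings.* We do not know the sign of $\partial G_{xy}/\partial J_{ab}$, but (10) controls its size.

PROPOSITION 3.4. *For $a\ne b$,*

$$\Big|\frac{\partial G_{xy}}{\partial J_{ab}}\Big|\le2N\big\{G_{xy}^{1/2}(G_{xa}+G_{xb}+G_{ya}+G_{yb})+G_{xa}G_{yb}+G_{xb}G_{ya}\big\}.$$

PROOF. Label the pairings $(xy|ab)$, $(xa|yb)$, $(xb|ya)$ by $1,2,3$. Write $P_j$ and $U_j$ for the corresponding values of $P$ and $U$, and put $A_j=P_j-U_j$. By (3),

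$$\frac{\partial G_{xy}}{\partial J_{ab}}=\langle\phi_x^1\phi_y^1\,\phi_a\cdot\phi_b\rangle-NG_{xy}G_{ab}=NU_1+P_2+P_3.$$

Inequality (10) applies to any two of the three pairings, so $|U_j+U_k|\le2(A_jA_k)^{1/2}$ for $j\ne k$. Since $2U_1=(U_1+U_2)+(U_1+U_3)-(U_2+U_3)$, we obtain

$$|U_1|\le A_1^{1/2}(A_2^{1/2}+A_3^{1/2})+\tfrac12(A_2+A_3).$$

Also $0\le P_2+P_3\le2(A_2+A_3)$ by (12). Finally, $A_1\le G_{xy}$,

$$A_2^{1/2}+A_3^{1/2}\le\tfrac12(G_{xa}+G_{xb}+G_{ya}+G_{yb}),$$

and $N/2+2\le2N$. □

**4. Other spin distributions.** The same argument applies to lattice fields whose length is not fixed.

PROPOSITION 4.1. *Replace $\mu_S$ in* (1) *by the measure on $\mathbb R^N$ with density proportional to $\exp(-\lambda|\phi|^4+a|\phi|^2)$, where $\lambda>0$ and $a\in\mathbb R$. Then Theorems 3.1 and 3.2 hold unchanged. Theorem 3.3 holds with $\max_xG_{xx}$ in place of $N^{-1}$.*

PROOF. Identities (3) and (4), and the nonnegativity in (2), use only rotation invariance and $J\ge0$. It remains to construct admissible approximations. Put $s=(2\lambda)^{1/2}$ and take

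$$F=B_m\prod_x(1+s\,\phi_x\cdot\phi_x/m)^{m^2},\qquad p_x=2sm-2a+\sum_yJ_{xy}.$$

These define an admissible measure for large $m$. With $u=|\phi_x|^2$, we have $(1+su/m)^{m^2}e^{-smu}\to e^{-\lambda u^2}$, so (8) converges pointwise to the required weight.

The inequality $\log(1+t)-t\le-t^2/\{2(1+t)\}$ for $t\ge0$ gives

$$(1+su/m)^{m^2}e^{-smu}\le\exp\Big\{-\frac{s^2u^2}{2(1+su/m_0)}\Big\},\qquad m\ge m_0.$$

The exponent on the right is asymptotic to $-sm_0u/2$ as $u\to\infty$. For large $m_0$ this decay outweighs the remaining Gaussian factors, and all moments converge by dominated convergence. □

**5. Application: the cubic lattice.** Return to unit spins. Let $V=(\mathbb Z/L\mathbb Z)^d$, with $L\ge4$ even, and let $J_{xy}=\beta$ for nearest neighbors and 0 otherwise. Write $|x|$ for the graph distance from the origin and $\chi_L(\beta)=\sum_xG_{0x}$. Define

$$\bar\chi(\beta)=\sup_L\chi_L(\beta),\qquad g_\beta(r)=\sup_L\max_{|x|=r}G_{0x},\qquad\beta_c=\inf\{\beta\ge0:\bar\chi(\beta)=\infty\}.$$

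THEOREM 5.1. *Let $N\ge2$ and $d\ge1$.*

(i) *For each $\beta\ge0$ the following are equivalent:* (a) $\bar\chi(\beta)<\infty$; (b) $g_\beta(r)=o(r^{1-d})$; (c) $g_\beta(r)\le Ce^{-cr}$ *for some $C,c>0$.*

(ii) *The function $\bar\chi^{-d}$, taken to be 0 where $\bar\chi=\infty$, is Lipschitz on bounded intervals. Hence the set of $\beta$ satisfying* (i)(a) *is open in $[0,\infty)$, and $\beta_c>0$. If $\beta_c<\infty$, then $\bar\chi(\beta_c)=\infty$ and, for some $c>0$,*

$$\bar\chi(\beta)\ge c\,(\beta_c-\beta)^{-1/d},\qquad0\le\beta<\beta_c.$$

PROOF. Clearly (c) implies (a) and (b). Theorem 3.3, with $\kappa=2d\beta$, shows that (a) implies (c). Under (b),

$$\psi_r(x)\le C_d\,\beta\,r^{d-1}\{g_\beta(r)+g_\beta(r+1)\}\le\tfrac12$$

for a sufficiently large $r$, uniformly in $L$ and $x$. So Theorem 3.3(i) gives (c).

For (ii), sum Proposition 3.4 over $y$ and over the edges $\{a,b\}$, with $x=0$. Using translation invariance and $G_{0y}\le G_{0y}^{1/2}$, we get

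$$|\chi_L'(\beta)|\le2N\Big\{4d\chi_L\sum_yG_{0y}^{1/2}+2d\chi_L^2\Big\}\le12dN\chi_L\sum_yG_{0y}^{1/2}.$$

By Theorem 3.3 the last sum is at most $C_dM^d$. Since $\chi_L\ge1/N$, we have

$$M\le1+8d\beta\chi_L\le(N+8d\beta)\chi_L.$$

Thus $|\chi_L'|\le C\chi_L^{d+1}$ on any bounded interval, with $C$ independent of $L$. The functions $\chi_L^{-d}$ are therefore uniformly Lipschitz there, and so is their infimum $\bar\chi^{-d}$. The remaining statements follow because $\bar\chi(0)=1/N$. □

To describe the model at $\beta_c$ we use the infrared bound. Put $\epsilon(k)=2\sum_{j=1}^d(1-\cos k_j)$.

THEOREM 5.2 ([9]). *For $\beta>0$, even $L$ and every nonzero $k$ in the dual torus,*

$$\sum_xG_{0x}e^{ik\cdot x}\le\frac1{\beta\,\epsilon(k)}.$$

THEOREM 5.3. *Let $N\ge2$ and $d\ge3$. Then $0<\beta_c<\infty$. At $\beta_c$ there is a translation-invariant and $O(N)$-invariant Gibbs state on $\mathbb Z^d$ whose two-point function satisfies, for some $C<\infty$ and all integers $n\ge1$,*

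$$\frac{n}{4d\beta_c}\le\sum_{|x|\le n}G_{0x}\le Cn^2.\tag{14}$$

PROOF. For real $f$ with Fourier transform $\hat f$, Theorem 5.2 gives

$$\sum_{x,y}f_xf_yG_{xy}\le\frac{\chi_L}{L^d}|\hat f(0)|^2+\frac1{\beta L^d}\sum_{k\ne0}\frac{|\hat f(k)|^2}{\epsilon(k)}.\tag{15}$$

For $d\ge3$ the averages $L^{-d}\sum_{k\ne0}1/\epsilon(k)$ are bounded. Taking $f=\mathbf 1_0$ shows, as in [9], that $\chi_L\ge cL^d$ for large $\beta$. Hence $\beta_c<\infty$.

By Theorem 5.1 there are $L_j\to\infty$ with $\chi_{L_j}(\beta_c)\to\infty$. By the intermediate value theorem we can choose $\beta_j\le\beta_c$ such that

$$\chi_{L_j}(\beta_j)=\min\{\chi_{L_j}(\beta_c),L_j\}.$$

These values tend to infinity, and $\bar\chi$ is bounded on compact subsets of $[0,\beta_c)$. Therefore $\beta_j\to\beta_c$. Take a weakly convergent subsequence of the corresponding measures, extended periodically to $\mathbb Z^d$. The conditional distributions in finite sets are jointly continuous in $\beta$ and the boundary spins, so the limit is a Gibbs state at $\beta_c$. It inherits both invariances.

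In this state $\psi_r(0)\ge1$ for every $r$. Otherwise, for some $r$ and $\theta<1$, we would have $\psi_r(x)\le\theta$ at all sites of the $j$th torus for large $j$. Theorem 3.3(i) would then bound $\chi_{L_j}(\beta_j)$, a contradiction. Summing over $0\le r<n$ gives

$$n\le\sum_{r<n}\psi_r(0)\le4d\beta_c\sum_{|x|\le n}G_{0x}.$$

For the upper bound, note that $\chi_{L_j}(\beta_j)/L_j^d\to0$. So for finitely supported $f$, (15) becomes in the limit

$$\sum_{x,y}f_xf_yG_{xy}\le\beta_c^{-1}\sum_{x,y}f_xf_y\,\mathcal G(x-y),$$

where $\mathcal G$ is the lattice Green function, which satisfies $\mathcal G(x)\le C(1+|x|)^{2-d}$. Let $f$ be the indicator of $\{|x|\le2n\}$. The left side is at least $cn^d\sum_{|x|\le n}G_{0x}$, and the right side is at most $Cn^{d+2}$. □

The lower bound in (14) says that the correlations are not summable. The upper bound says that their average over a large ball tends to zero, so there is no long-range order.

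**6. Discussion.** For every $N$, finite susceptibility is equivalent to exponential decay. For $d\ge3$ the high-temperature phase cannot end in a jump from a state with bounded susceptibility. These conclusions were previously available for $N\le4$, and the present proof treats all $N\ge2$ in the same way.

Our inequalities are weaker in form than those known for small $N$. We have not proved that $U(xz|yw)\le0$ for all choices of the four sites. That would remove the factor 2 and the second product from (13). It would also improve the exponent $1/d$ in Theorem 5.1 to the mean-field value 1. We have not obtained the refinement of [13], in which the correlations inside $S$ are computed in $S$ alone.

We have also not proved monotonicity in the couplings. So we do not exclude further intervals of exponential decay above $\beta_c$, although Theorem 5.1 shows that the susceptibility would diverge at their endpoints. Finally, Theorem 5.3 constructs one critical state and does not assert that it is the only Gibbs state at $\beta_c$.
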